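# Thurston's characterization theorem for transcendental meromorphic functions and finite type maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a postsingularly finite topological model of a transcendental meromorphic function is realized by a meromorphic function if and only if it has no Thurston obstruction. Nothing is assumed about growth, poles, critical points or asymptotic tracts. The same criterion holds for finite type maps of infinite degree defined on arbitrary open subsets of closed surfaces of any genus. From this general form we deduce the transcendental analogue of the Cui–Tan theorem, in which singular orbits may converge to attracting cycles and the singular set may be infinite.

## 1. Introduction

### 1.1 Previous results

Thurston's theorem [DH] says that a postcritically finite branched covering of the sphere with hyperbolic orbifold is equivalent to a rational map if and only if it has no obstructing multicurve. Cui–Tan [CT] and Zhang–Jiang [ZJ] extended it to maps whose critical orbits may converge to attracting cycles. In infinite degree the following was known.

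* **Entire maps.** Hubbard, Schleicher and Shishikura [HSS] treated exponential maps. Shemyakov [She] treated the functions $\int e^{p}$, with $p$ a polynomial, and their compositions. Van Strien treated real entire maps [vS1] and then all postsingularly finite entire maps [vS2]. In these cases the only obstructions are Levy cycles.
* **Meromorphic maps.** Prochorov [Pr] treated a class of maps with four postsingular points. Chen, Jiang and Keen [CJK] gave an analytic criterion for special families. Schleicher and Shemyakov [Sch] have announced the multicurve criterion for finite compositions of structurally finite maps and rational maps.
* **Infinite singular orbits.** Bogdanov [Bo] studied entire maps with escaping singular orbits, which we do not consider. I know of no general transcendental counterpart of the Cui–Tan theorem.

### 1.2 Obstructions

All homeomorphisms preserve orientation. Let $\Sigma$ be a closed connected oriented surface, let $K\subset\Sigma$ be a finite disjoint union of points and closed discs, and put $X=\Sigma\setminus K$. Let $f:Y\to X$ be a covering map, where $Y\subset X$ is open and nonempty, and possibly disconnected.

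A simple closed curve in $X$ is *essential* if it bounds no disc in $\Sigma$ containing at most one point of $K$. A *multicurve* is a nonempty family of disjoint, pairwise non-isotopic essential curves. A *lift* of a curve $\gamma$ is a component of $f^{-1}(\gamma)$ that is a **closed** curve. The Thurston matrix of a multicurve $\Gamma$ is
$$
(M_\Gamma)_{\delta\gamma}=\sum_{\substack{\gamma'\text{ lift of }\gamma\\ \gamma'\text{ isotopic to }\delta\text{ in }X}}\frac1{\deg(f:\gamma'\to\gamma)},\qquad \gamma,\delta\in\Gamma .
$$
In all our settings the entries are finite by Grötzsch's inequality; see (2.1).

We call $\Gamma$ a *Thurston obstruction* if $M_\Gamma$ has spectral radius at least $1$. An example is a *Levy cycle*: a multicurve $(\gamma_i)_{i\in\mathbb Z/p}$ in which each $\gamma_i$ is isotopic to a degree one lift of $\gamma_{i+1}$.

### 1.3 New results

A *topological meromorphic map* is a map $f=\phi_0^{-1}\circ g_0\circ\psi_0:\mathbb C\to\widehat{\mathbb C}$, where $g_0$ is transcendental meromorphic and $\phi_0,\psi_0$ are homeomorphisms of $\widehat{\mathbb C}$ and $\mathbb C$ respectively. This is the usual assumption of parabolic type, and it is clearly necessary for realization. We write $S(f)$ for the closed set of singular values.

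A *realization of $f$ relative to $K$* is a meromorphic function $\phi\circ f\circ\psi^{-1}$, where $\phi,\psi$ are homeomorphisms of $\widehat{\mathbb C}$ that are isotopic relative to $K$, and $\psi(\infty)=\infty$.

**Theorem A.** *Let $f$ be a topological meromorphic map. Let $A\subset\widehat{\mathbb C}$ be finite, with $|A|\ge3$ and $S(f)\cup f(A\setminus\{\infty\})\subset A$. Then $f$ has a realization relative to $A$ if and only if it has no Thurston obstruction in $\widehat{\mathbb C}\setminus A$. The realization is unique up to affine conjugacy.*

The criterion is a special case of the next theorem, in which the domain is arbitrary.

**Theorem B.** *Let $A\subset\Sigma$ be finite, with $X=\Sigma\setminus A$ of negative Euler characteristic. Let $f:Y\to X$ be a covering, with $Y\subset X$ open and nonempty, that has infinite degree on every component of $Y$. Assume that $\phi_0 f\psi_0^{-1}$ is holomorphic for some homeomorphisms $\phi_0,\psi_0$ of $\Sigma$ onto two Riemann surfaces. Then the following are equivalent.*

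1. *There are homeomorphisms $\phi,\psi$ of $\Sigma$ onto one Riemann surface, isotopic relative to $A$, such that $\phi f\psi^{-1}$ is holomorphic.*
2. *$f$ has no Thurston obstruction.*
3. *The pullback map on Teichmüller space (§2.2) has a unique fixed point, and every orbit converges to it.*

Theorem B covers the postsingularly finite models of all transcendental finite type maps in the sense of Epstein [Ep]. These include self-maps of $\mathbb C^*$, maps with infinitely many essential singularities, and maps with a natural boundary.

The degree hypothesis excludes only the classical case. If some component of $Y$ has finite degree, then it is the complement of a finite set and $f$ extends to a finite branched covering of $\Sigma$. For that case see [DH, BMW].

**Theorem C.** *Let $f:\mathbb C\to\widehat{\mathbb C}$ be a quasiregular topological meromorphic map. Let $U\Subset\mathbb C$ be a nonempty finite union of smoothly bounded Jordan domains with disjoint closures, and let $A\subset\widehat{\mathbb C}\setminus\overline U$ be finite. Suppose that $f$ is holomorphic on $U$ and*
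$$
f(\overline U)\subset U,\qquad S(f)\cup f(A\setminus\{\infty\})\subset A\cup U .
$$
*Put $K=A\cup\overline U$. Then $f$ has a realization relative to $K$, with $\phi,\psi$ quasiconformal and conformal on $U$, if and only if it has no Thurston obstruction in $\widehat{\mathbb C}\setminus K$. Such a realization is unique up to affine conjugacy.*

**Corollary D.** *In Theorem C, suppose that $f$ has no poles. Then $f$ is realized if and only if it has no Levy cycle. In particular, $f$ is realized by a hyperbolic entire function whenever both of the following hold:*

* *every finite point of $A$ eventually maps into $U$;*
* *every cycle of components of $U$ has a member $U_0$ such that $f$ is not injective on the component of $f^{-1}(U)$ containing $U_0$.*

When there are poles, Levy cycles do not suffice. An example is given in §9.

### 1.4 Method and credit

The strategy for Theorem B builds on van Strien's [vS2]. From that paper we take three ideas:

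* follow a Teichmüller ray whose foliation remains short under all pullbacks;
* extract a limiting density along that ray;
* obtain a Levy cycle from disjoint lifts of bounded degree.

Geometric limits of nearly extremal pushforwards go back to McMullen [Mc1, Mc2] and to [HSS]. No result of [vS2] is assumed here.

For an entire map, every lift of a curve bounds a disc that is mapped properly onto a disc. This fails once there are poles. We replace it by a local analysis on lifted cylinders (§5), and by a selection of flat squares followed by an index count on finite covers of a geometric limit (§6). Neither argument uses any information about $\partial Y$.

That freedom is what gives Theorem C. In §8 we turn a map with attracting cycles into a postsingularly finite map with a natural boundary, and apply Theorem B to it.

## 2. Preliminaries

Until §7, unless stated otherwise, $f$ is as in Theorem B. Give $\Sigma$ the complex structure induced by $\phi_0$. Choose a quasiconformal $\psi_1$ isotopic to $\psi_0$ relative to $A$, and replace $f$ by $f\psi_0^{-1}\psi_1$. This changes neither condition 1 nor the Thurston matrices. So **we may assume that $f$ is quasiregular**.

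### 2.1 Standard facts

Let $\mathcal B$ be the open unit ball of Beltrami differentials on $X$. For $\mu\in\mathcal B$, let $X_\mu$ be $X$ with the corresponding complex structure. Let $\mathcal T$ be the Teichmüller space of $X$, with base point $o=[0]$. Its metric $d_T$ is half the logarithm of the least dilatation.

For a Riemann surface $R$, let $Q(R)$ be the space of integrable holomorphic quadratic differentials, with norm $\|q\|=\int|q|$. The vertical and horizontal foliations $V(q)$ and $H(q)$ have transverse measures $|\operatorname{Re}\sqrt q|$ and $|\operatorname{Im}\sqrt q|$.

**(T1)** [EE, GL] The projection $\mathcal B\to\mathcal T$ is a holomorphic split submersion with connected fibres. The cotangent space at $[\mu]$ is $Q(X_\mu)$, and $d_T$ is the path metric of the dual norm. Closed balls are compact.

For $q\in Q(X)$ of norm one, put $\mu_t=\tanh(t)\,\bar q/|q|$. Then $\tau_q(t)=[\mu_t]$ is a unit speed geodesic ray depending continuously on $q$, and these rays cover $\mathcal T$. If $x+iy$ is a natural coordinate of $q$, then
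$$\zeta_t=e^tx+ie^{-t}y$$
is a natural coordinate of a differential $q_t\in Q(X_{\mu_t})$. We have $V(q_t)=e^tV(q)$ and $H(q_t)=e^{-t}H(q)$.

**(T2)** [HM, St] The map $q\mapsto V(q)$ is a homeomorphism from $Q(X_\mu)$ onto the space of measured foliations. Differentials whose nonsingular horizontal trajectories are all closed are dense in $Q(X_\mu)$.

**(T3)** [Ke, Mi] Extremal length and intersection number are continuous. For $q\in Q(X_\mu)$,
$$\operatorname{Ext}_{[\mu]}V(q)=\operatorname{Ext}_{[\mu]}H(q)=i(V(q),H(q))=\|q\|.$$
For an essential curve $\gamma$, the number $1/\operatorname{Ext}_\tau\gamma$ is the largest modulus of an annulus in its class. Moreover,
$$
\operatorname{Ext}_{\tau'}G\le e^{2d_T(\tau,\tau')}\operatorname{Ext}_\tau G,\qquad i(G,G')^2\le\operatorname{Ext}_\tau G\cdot\operatorname{Ext}_\tau G' .
$$

**(T4)** [St, DLR] The infimum $\ell_q(\gamma)$ of flat lengths in the class of $\gamma$ satisfies $\ell_q(\gamma)\le i(\gamma,V(q))+i(\gamma,H(q))$. A closed nonsingular flat geodesic $\gamma$ is essential, minimizes length in its class, and satisfies $i(\gamma,V(q))=\int_\gamma|\operatorname{Re}\sqrt q|$.

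**(T5)** [St, §11] Up to a null set, $X$ is a finite disjoint union of maximal vertical cylinders of $q$ and of minimal components of $V(q)$. Let $I$ be a horizontal segment in a minimal component $\Omega$. First return to $I$ divides $\Omega$, up to a null set, into at most $N_q$ embedded open flat rectangles with horizontal sides on $I$. The bound $N_q$ does not depend on $I$.

**(T6)** [CEG; Mc1, Appendix] Let $X_n=\mathbb D/\Pi_n$ be finite area hyperbolic surfaces of one topological type, with injectivity radius at the image of $0$ bounded below. Then a subsequence converges geometrically to a finite area surface $S=\mathbb D/\Pi$. This means that there are smooth embeddings $\iota_n$ into $X_n$, defined on compact cores that exhaust $S$, whose lifts to $\mathbb D$ tend to the identity in $C^1$ on compact sets. The induced homomorphisms $\alpha_n:\Pi\to\Pi_n$ satisfy $\alpha_n(T)\to T$ for each $T\in\Pi$.

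### 2.2 The pullback map

For a holomorphic covering $h$, let $h_*r$ be the sum of the pullbacks of $r$ by the local inverse branches. If $r$ is integrable and holomorphic, the sum converges in $L^1$ and locally uniformly, and $\|h_*r\|\le\|r\|$.

**Lemma 2.1.** *Let $R,R'$ be connected Riemann surfaces, $W\subset R'$ open, and $h:W\to R$ a holomorphic covering. Suppose that $h$ has infinite degree on every component of $W$, or that $R'\setminus W$ has positive area. Then $\|h_*r\|<\|r\|$ for every nonzero $r\in Q(R')$.*

*Proof.* In the second case, $\|h_*r\|\le\int_W|r|<\|r\|$. In the first case, suppose equality holds and put $p=h_*r\neq0$. Equality in the triangle inequality gives $r/h^*p\ge0$ almost everywhere. This meromorphic function is therefore a positive constant on each component of $W$. But $h^*p$ has infinite area on each component, whereas $r$ is integrable. ∎

For $\mu\in\mathcal B$, let $P\mu$ be the pulled back structure $f^*\mu$ on $Y$, and $0$ on $X\setminus Y$. Put $Y_k=f^{-k}(X)$. By induction:

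* $f^k:Y_k\to X$ is a covering, holomorphic from the structure $P^k\mu$ to the structure $\mu$;
* outside $Y_k$, the differential $P^k\mu$ does not depend on $\mu$.

**Lemma 2.2.** *The formula $\sigma[\mu]=[P\mu]$ defines a map $\sigma:\mathcal T\to\mathcal T$ that strictly decreases distances. If the orbit of $o$ is bounded, then condition 3 of Theorem B holds. Condition 3 implies condition 1.*

*Proof.* The map $P$ is holomorphic. Its derivative at $\mu$ sends a Beltrami differential $\nu$ on $X_\mu$ to $f^*\nu$, extended by zero. For $r\in Q(X_{P\mu})$ we have $\int r\,f^*\nu=\int(f_*r)\,\nu$. By (T1), the map $\mu\mapsto[P\mu]$ has zero derivative along the connected fibres of $\mathcal B\to\mathcal T$. So it descends to a holomorphic map $\sigma$ with coderivative $f_*$.

By Lemma 2.1 and finite dimensionality, $\|D\sigma\|<1$ at every point. Integration along geodesics shows that $\sigma$ strictly decreases distances.

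Let $\tau$ be a limit point of $(\sigma^no)$. The numbers $d_T(\sigma^no,\sigma^{n+1}o)$ are nonincreasing, so $d_T(\tau,\sigma\tau)=d_T(\sigma\tau,\sigma^2\tau)$. Hence $\tau$ is fixed, and every orbit is bounded. Any limit point $\tau'$ of any orbit satisfies $d_T(\sigma\tau',\tau)=d_T(\tau',\tau)$, so $\tau'=\tau$.

Finally, if $[P\mu]=[\mu]$, there is a conformal map $\psi:X_{P\mu}\to X_\mu$ isotopic to the identity. Take $\phi=\mathrm{id}:X\to X_\mu$. ∎

### 2.3 Lifts of curves

An annulus about $\gamma$ lifts to disjoint annuli about the lifts of $\gamma$, with moduli divided by the degrees. So for essential $\gamma,\delta$ and $\tau\in\mathcal T$, Grötzsch's inequality gives
$$
\operatorname{Ext}_{\sigma^k\tau}(\delta)\sum_{\gamma'}\frac1{\deg(f^k|\gamma')}\le\operatorname{Ext}_\tau(\gamma), \tag{2.1}
$$
where $\gamma'$ runs over the lifts of $\gamma$ under $f^k$ that are isotopic to $\delta$.

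Call a closed disc in $\Sigma$ *small* if its boundary lies in $X$ and it contains at most one point of $A$.

**Lemma 2.3.** *Let $\Delta$ be a small disc and $\beta$ a lift of $\partial\Delta$. Then the component of $f^{-1}(\Delta\setminus A)$ containing $\beta$ lies in a small disc bounded by $\beta$. In particular, a simple closed curve with an essential lift is essential.*

*Proof.* Since $\beta$ is closed, this component is a finite cover of $\Delta\setminus A$. In the structure $P0$, its interior is therefore conformally a disc or a punctured disc. An injective holomorphic map from a punctured disc to a compact Riemann surface extends injectively over the puncture. So the component becomes a closed disc after adding at most one point. Only that point can belong to $A$, because $Y\subset X$. ∎

We will also use the following consequence of isotopy lifting: if $i(\gamma,\delta)=0$, then $i(\gamma',\delta')=0$ for all lifts $\gamma',\delta'$ of these curves under the same iterate.

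## 3. Holomorphic maps are unobstructed

This is the classical length–area argument of [DH].

**Proposition 3.1.** *Let $X=\Sigma\setminus K$ be as in §1.2, with $\Sigma$ a Riemann surface and $X$ hyperbolic. Let $h:Y\to X$ be a holomorphic covering, with $Y\subset X$, that has a Thurston obstruction. Then $X\setminus Y$ has zero area, and $h$ has finite degree on some component of $Y$.*

*Proof.* Choose a nonzero vector $v\ge0$ with $M_\Gamma v\ge v$, and discard the curves with $v_\gamma=0$. By Strebel's solution of the moduli problem [St, §21], after rescaling $v$ there is $q\in Q(X)$ made of flat cylinders $C_\gamma$ in the classes $\gamma\in\Gamma$, with moduli $v_\gamma$. Let $\ell_\gamma$ be their circumferences, so that $\|q\|=\sum\ell_\gamma^2v_\gamma$.

Let $C'$ be an annular component of some $h^{-1}(C_\gamma)$, in the class $\delta\in\Gamma$. Its core curves have $q$-length at least $\ell_\delta$. Hence
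$$\int_{C'}|q|\ge\ell_\delta^2\operatorname{mod}C',$$
with equality only if $|q/h^*q|$ is constant on $C'$. These annuli are disjoint, so
$$
\|q\|\ge\sum_{C'}\int_{C'}|q|\ge\sum_\delta\ell_\delta^2(M_\Gamma v)_\delta\ge\|q\| .
$$
Thus equality holds throughout, and $Y$ has full area. Moreover $q/h^*q$ is a nonzero constant on some $C'$, and hence on a whole component of $Y$. Since $q$ is integrable, that component has finite degree. ∎

A realization has the same Thurston matrices as $f$. So Proposition 3.1 proves $1\Rightarrow2$ in Theorem B. It also proves necessity in Theorem C, where $Y$ omits a neighbourhood of $\overline U$.

## 4. The limit density

Throughout §§4–6, fix $q\in Q(X)$ of norm one, an integer $k\ge1$, and a measured foliation $G\ne0$. Assume that
$$
E(t):=e^{2t}\operatorname{Ext}_{\sigma^k\tau_q(t)}G\le\Lambda<\infty\qquad(t\ge0). \tag{4.1}
$$

Put $F=f^k$ and $X^k_t=X_{P^k\mu_t}$. Let $r_t\in Q(X^k_t)$ be the differential with $V(r_t)=e^tG$. Then $\|r_t\|=E(t)$.

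Lift the natural coordinates $x,y$ of $q$ to $Y_k$. The measure $dm=dx\,dy$ on $Y_k$ is the area form of $F^*q_t$ for every $t$. Define a function on $Y_k$ by
$$u_t=r_t/F^*q_t .$$

The following proposition is a version, for arbitrary domains, of the limiting density in [vS2].

**Proposition 4.1.** *The function $E$ is nondecreasing, with limit $E_\infty\in(0,\Lambda]$. As $t\to\infty$, the functions $u_t$ converge in $L^1(Y_k,m)$ to a function $u\ge0$ with $\int u\,dm=E_\infty$.*

*Proof.* Fix $s<t$. The form $\omega=e^{s-t}\operatorname{Re}\sqrt{r_t}$, defined up to sign, represents $e^sG$. The identity $X^k_s\to X^k_t$ is quasiconformal. So the pointwise norm of $\omega$ on $X^k_s$ is a measurable conformal metric $\rho$ of finite area. We claim that
$$
\int\rho\,|\varphi|^{1/2}\ge i(H(\varphi),e^sG)\qquad\text{for all }\varphi\in Q(X^k_s). \tag{4.2}
$$

Suppose first that $\varphi$ has closed horizontal trajectories. Quasiconformal maps are absolutely continuous on almost every trajectory $\gamma$, and for such $\gamma$ we have $\int_\gamma\rho\ge\int_\gamma|\omega|\ge i(\gamma,e^sG)$. Integrating over the trajectories gives (4.2). Both sides of (4.2) are continuous in $\varphi$, so (T2) gives the general case.

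Taking $\varphi=r_s$ gives $\int\rho|r_s|^{1/2}\ge E(s)$. Therefore
$$
\int\bigl(\rho-|r_s|^{1/2}\bigr)^2\le\int\rho^2-E(s). \tag{4.3}
$$

On $Y_k$, write locally $\sqrt{u_t}=a_t+ib_t$. Then
$$
\pm\omega=a_t\,d(e^sx)-e^{-2(t-s)}b_t\,d(e^{-s}y),\qquad \rho^2=\bigl(a_t^2+e^{-4(t-s)}b_t^2\bigr)\,dm .
$$
Outside $Y_k$ the two conformal structures agree almost everywhere, so $\rho^2=e^{-2(t-s)}|r_t|$ there. Put
$$D(t)=\int_{Y_k}b_t^2\,dm+\int_{X\setminus Y_k}|r_t| .$$
Then $\int\rho^2\le E(t)-(1-e^{-2(t-s)})D(t)$, and (4.3) yields
$$
\int\bigl(\rho-|r_s|^{1/2}\bigr)^2+\bigl(1-e^{-2(t-s)}\bigr)D(t)\le E(t)-E(s). \tag{4.4}
$$

So $E$ is nondecreasing, and $E_\infty\ge E(0)>0$. Taking $s=t-1$ shows that $D(t)\to0$.

The quantity $(a_t^2+e^{-4(t-s)}b_t^2)^{1/2}$ differs from $|u_t|^{1/2}$ by at most $|b_t|$. Hence (4.4) also gives
$$
\bigl\||u_t|^{1/2}-|u_s|^{1/2}\bigr\|_{L^2(m)}\le\sqrt{E(t)-E(s)}+\sqrt{D(t)} .
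$$
Thus $|u_t|^{1/2}$ converges in $L^2$, and $|u_t|$ converges in $L^1$ to some $u\ge0$. Since $D(t)\to0$, its integral is $E_\infty$. Finally, $\bigl|u_t-|u_t|\bigr|=2|b_t|\,|u_t|^{1/2}$, which tends to zero in $L^1$ by the Cauchy–Schwarz inequality. ∎

By (T5), the mass of $u$ lies over the vertical cylinders and the minimal components of $q$. We treat these in turn.

## 5. Mass over cylinders

**Proposition 5.1.** *Suppose that $u=0$ almost everywhere over the minimal components of $V(q)$. Then $G$ has a cylinder of closed leaves. If $w_G>0$ is the least transverse measure of a maximal cylinder of $G$, then*
$$
\sum_C\sum_{\delta}\frac{\operatorname{mod}C}{\deg(F|\delta)}\ \ge\ \frac{w_G^2}{\Lambda}.
$$
*Here $C$ runs over the maximal vertical cylinders of $q$, and $\delta$ runs over the essential lifts under $F$ of the core of $C$.*

*Proof.* Let $C$ have width $w$ and circumference $\ell$, and let $C'$ be a component of $F^{-1}(C)$. On $C'$ the function $u_t$ is holomorphic in $\zeta_t$, so $\partial_yu_t=ie^{-2t}\partial_xu_t$. In the limit, $\partial_yu=0$ in the sense of distributions. If $C'$ is an infinite strip, integrability forces $u=0$ on $C'$.

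Otherwise $C'=(0,w)\times\mathbb R/\ell'\mathbb Z$, where $\ell'=\ell\deg(F|C')$. By Cauchy's theorem, the mean of $u_t$ on a vertical circle does not depend on $x$. So $u$ equals a constant $c$ on $C'$. Put $L=\ell'\sqrt c$. Then
$$
\int_{C'}u\,dm=cw\ell'=L^2\,\frac{\operatorname{mod}C}{\deg(F|C')}. \tag{5.1}
$$

Suppose that $c>0$, and let $\delta$ be the core of $C'$. We show that $\delta$ is essential and isotopic to a closed leaf of $G$, and that $L\le E_\infty/w_G$.

In the coordinate $z=e^t\zeta_t/\ell'$, the cylinder $C'$ has circumference $1$ and length tending to infinity, and
$$e^{2t}r_t=\ell'^{\,2}u_t\,dz^2 .$$
The mean of $|u_t-c|$ over $C'$ tends to zero. So we can choose a subcylinder of length $4$, depending on $t$, on which the mean also tends to zero. Translate it to $|\operatorname{Re}z|<2$. Since $u_t$ is holomorphic, $u_t\to c$ uniformly on $|\operatorname{Re}z|\le1$.

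On the strip $|\operatorname{Re}z|<1$, let $\Phi_t$ be the primitive of $\ell'\sqrt{u_t}$ with $\Phi_t(0)=0$. Then $\Phi_t'\to L$ uniformly, so $\Phi_t$ is univalent for large $t$. Also
$$\Phi_t(z+i)=\Phi_t(z)+\lambda_t,\qquad\lambda_t\to iL .$$
For large $t$, the arc $\Phi_t^{-1}[0,\lambda_t]$ projects to a closed nonsingular $r_t$-geodesic homotopic to $\delta$. By (T4), $\delta$ is essential and
$$
e^t\,i(\delta,G)=e^{-t}|\operatorname{Re}\lambda_t| .
$$
The curve $\delta$ does not depend on $t$, so $i(\delta,G)=0$. It follows that $\operatorname{Re}\lambda_t=0$, so the geodesic is vertical.

The vertical cylinder of $r_t$ containing this geodesic has circumference $e^{-t}|\lambda_t|$ and width at least $e^tw_G$. Its area is at most $E(t)$. Letting $t\to\infty$ gives $w_GL\le E_\infty$, as claimed.

Now sum (5.1) over all $C'$ with $c>0$. The left sides add up to $E_\infty>0$. So the sum in the statement is at least $w_G^2/E_\infty\ge w_G^2/\Lambda$. ∎

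## 6. Mass over minimal components

Let $\mathsf g$ be the genus of $\Sigma$, and put
$$N=6\mathsf g+|A| .$$
A multicurve has at most $3\mathsf g-3+|A|\le N$ elements.

**Proposition 6.1.** *In addition to (4.1), assume that $k>N^2$ and*
$$
\sup_{t\ge0}\ e^{2t}\operatorname{Ext}_{\sigma^j\tau_q(t)}V(q)<\infty\qquad(0\le j\le k). \tag{6.1}
$$
*If $u$ has positive integral over a minimal component $\Omega$ of $V(q)$, then $f$ has a Levy cycle.*

*Proof.* **Step 1: flat squares.** Choose $\varepsilon>0$ and a set $B\subset\Omega$ of positive flat area such that every point of $B$ has an $F$-preimage at which $u\ge2\varepsilon$. Put $a=\operatorname{area}(B)/(2N_q)$.

Apply (T5) to a segment of length at most $1/n$. One of the rectangles, $R_n$, meets $B$ in area at least $2a$. Its width is at most $1/n$, so its height is at least $2an$. It therefore becomes a square for $q_{t_n}$ at a time $t_n\to\infty$. The side of this square is at most $1$.

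Let $R_n'$ be the concentric square whose area is smaller by $a$. It meets $B$ in area at least $a$, and its distance from $\partial R_n$ is at least $a/4$. The set of points over $R_n'$ at which $u\ge2\varepsilon$ has $m$-measure at least $a$.

Since $u_{t_n}\to u$ in $L^1$, for large $n$ there is a point $p_n'\in Y_k$ with the following two properties:

* $|u_{t_n}(p_n')|\ge\varepsilon$;
* $p_n=F(p_n')$ is the centre of an embedded nonsingular flat disc of radius $a/4$ for $q_{t_n}$.

Write $X_n=X_{\mu_{t_n}}$, $q_n=q_{t_n}$ and $r_n=r_{t_n}$.

**Step 2: the hyperbolic injectivity radius of $X_n$ at $p_n$ is bounded below.** Suppose not. By the collar lemma, along a subsequence, $p_n$ is the point $z=1$ of a homotopically nontrivial annulus $\{e^{-L_n}<|z|<e^{L_n}\}$ with $L_n\to\infty$.

Write $q_n=\varphi_n(z)\,dz^2/z^2$ there. The circular mean of $|\varphi_n|$ is convex in $\log|z|$, and $\|q_n\|=1$. So its value on $|z|=1$ is at most $1/(4\pi L_n)$. The flat length of that circle therefore tends to zero. But a nontrivial loop through $p_n$ must leave the flat disc of radius $a/4$. This is a contradiction.

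**Step 3: a subsurface with a finite cover.** Write $X_n=\mathbb D/\Pi_n$. Write the component of $Y_k$ containing $p'_n$ as $\mathbb D/\Pi_n'$, where $\Pi_n'\subset\Pi_n$ and $0$ lies over $p_n'$. Take $S=\mathbb D/\Pi$, $\iota_n$ and $\alpha_n$ from (T6).

After passing to a diagonal subsequence, for each $T\in\Pi$ the statement $\alpha_n(T)\in\Pi_n'$ is either eventually true or eventually false. Let $\Pi'$ be the subgroup of those $T$ for which it is eventually true.

Lift $q_n$ and $r_n$ to $\mathbb D$. Every point of $\mathbb D$ has a neighbourhood that injects into all the $X_n$. On it, the $L^1$ norms of $q_n$ and $r_n$ are at most $1$ and $\Lambda$. So along a subsequence they converge locally uniformly, to $q_\infty\in Q(S)$ and to a holomorphic differential $r_\infty$ on $\mathbb D$.

The Schwarz lemma, applied to the flat disc, gives $|q_n(0)|\ge a^2/16$. Hence $q_\infty(0)\ne0$ and $|r_\infty(0)|\ge\varepsilon|q_\infty(0)|$. Let $\Delta_0$ be a disc about $0$ that injects into all the $X_n$. Since $u$ is real,
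$$
\int_{\Delta_0}\bigl|\operatorname{Im}(r_n/q_n)\bigr|\,|q_n|\le\|u_{t_n}-u\|_{L^1(m)}\longrightarrow0 .
$$
So the meromorphic function $r_\infty/q_\infty$ is real near $0$. Thus
$$r_\infty=c\,q_\infty\ \text{ on }\mathbb D,\qquad c\ne0 .$$

Suppose that $T_1,\dots,T_J\in\Pi$ lie in distinct cosets $\Pi'T_i$. For large $n$, the discs $\alpha_n(T_i)\Delta_0$ project injectively and disjointly into $Y_k$. In the limit,
$$J\,|c|\int_{\Delta_0}|q_\infty|\le\Lambda .$$
Hence $\Pi'$ has finite index in $\Pi$, and so it is finitely generated. Checking on its generators and on coset representatives gives $\alpha_n^{-1}(\Pi_n')=\Pi'$ for large $n$.

Let $Z\subset S$ be a compact core whose interior contains the base point and all zeros of $q_\infty$ in $S$. Let $Z'$ be its preimage in $S'=\mathbb D/\Pi'$. For large $n$, the embedding $\iota_n$ lifts to a diffeomorphism from $Z'$ onto a component $Z^k$ of $F^{-1}(\iota_nZ)$. The pullback of $r_n$ by this diffeomorphism tends uniformly to $r_\infty$.

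Put $Z^j=f^{k-j}(Z^k)$, which is a component of $f^{-j}(\iota_nZ)$. We obtain compact connected subsurfaces of $X$, depending on $n$, and finite coverings
$$
Z^k\xrightarrow{\,f\,}Z^{k-1}\xrightarrow{\,f\,}\cdots\xrightarrow{\,f\,}Z^0=\iota_n(Z).
$$

**Step 4: an index count.** Each boundary curve $\beta$ of $Z^k$ corresponds to a cusp of $S'$. Let $\kappa(\beta)-2$ be the order of $r_\infty$ at that cusp. Since $q_\infty$ has at most simple poles,
$$\kappa(\beta)=\deg(F|\beta)\,(2+\operatorname{ord}q_\infty)\ge\deg(F|\beta)\ge1,$$
where the order of $q_\infty$ is taken at the image cusp. The genus $\mathsf g'$ of $Z^k$ is at most $\mathsf g$. Counting the zeros and poles of $r_\infty$ on the compactification of $S'$ gives
$$
\sum_\beta\bigl(\kappa(\beta)-2\bigr)\le4\mathsf g'-4. \tag{6.2}
$$

Call $\beta$ *trivial* if it bounds a disc in $X$ disjoint from the interior of $Z^k$. Orient $\beta$ as the boundary of the side away from $Z^k$. By uniform convergence, for large $n$ the function $r_n(\dot\beta,\dot\beta)$ winds $\kappa(\beta)$ times about $0$. If $\beta$ is trivial, this winding number is $2$ plus the number of zeros of $r_n$ in the disc. So **$\kappa(\beta)\ge2$ for trivial $\beta$**.

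Let $b$ be the number of nontrivial boundary curves. Let $\widehat Z$ be $Z^k$ with the discs of the trivial ones filled in. No component of $X\setminus\widehat Z$ is a disc, so $2-b\ge\chi(\widehat Z)\ge\chi(X)$. Thus $b\le2\mathsf g+|A|$. Only these $b$ terms of (6.2) can be negative, and each is at least $-1$. We draw two conclusions.

* **(a)** Every boundary curve $\beta$ of $Z^k$ satisfies $\deg(F|\beta)\le\kappa(\beta)\le4\mathsf g-2+b\le N$.
* **(b)** $Z^k$ is not contained in a small disc. Otherwise $\mathsf g'=0$ and $b\le2$, and (6.2) would give $-2\le-4$.

**Step 5: $Z^{k-1}$ has an essential boundary curve.** Suppose that every boundary curve of $Z^{k-1}$ bounds a small disc. If one of these discs contained $Z^{k-1}$, Lemma 2.3 would put $Z^k$ in a small disc, contrary to (b).

So $X$ is obtained from $Z^{k-1}$ by attaching discs and once-punctured discs, possibly none. Hence $\pi_1(Z^{k-1})\to\pi_1(X)$ is onto. The preimage of $Z^{k-1}$ in each component of $Y$ is then connected. The component of $Y$ containing $Z^k$ therefore has finite degree, contrary to the hypothesis of Theorem B.

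Let $\beta_{k-1}$ be an essential boundary curve of $Z^{k-1}$, and put $\beta_j=f^{k-1-j}(\beta_{k-1})\subset\partial Z^j$. All these curves are essential, by Lemma 2.3. Some boundary curve of $Z^k$ covers $\beta_{k-1}$, so (a) gives
$$
\deg(f^{k-1}:\beta_{k-1}\to\beta_0)\le N. \tag{6.3}
$$

**Step 6: for large $n$, the curves $\beta_j$ have pairwise intersection number zero.** The embeddings $\iota_n$ extend over longer and longer cusp annuli, so $\operatorname{Ext}_{\tau_q(t_n)}\beta_0\to0$. By (2.1) and (6.3),
$$\operatorname{Ext}_{\sigma^j\tau_q(t_n)}\beta_j\longrightarrow0 .$$

At the same points $\sigma^j\tau_q(t_n)$, both $V(q_n)=e^{t_n}V(q)$ and $H(q_n)=e^{-t_n}H(q)$ have bounded extremal length. For the first this is (6.1). For the second, use (T3) and the bound $d_T(o,\sigma^j\tau_q(t))\le d_T(o,\sigma^jo)+t$. By (T3) and (T4),
$$
\ell_{q_n}(\beta_j)\le i(\beta_j,V(q_n))+i(\beta_j,H(q_n))\longrightarrow0 .
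$$

Fix compact collars in $S$ about the boundary curves of $Z$, free of zeros of $q_\infty$. A curve with positive intersection number with $\beta_0$ must travel from $\beta_0$ to the boundary of the corresponding collar in $X_n$. Its $q_n$-length is thus bounded below independently of $n$. Hence $i(\beta_0,\beta_j)=0$ for large $n$. Lifting by $f^l$ gives $i(\beta_l,\beta_{l+j})=0$ whenever $l+j\le k-1$.

**Step 7: the Levy cycle.** Fix a large $n$. By Step 6, the curves $\beta_0,\dots,\beta_{k-1}$ lie in at most $N$ isotopy classes, and these form a multicurve.

There are at least $N^2$ maps $\beta_{j+1}\to\beta_j$. By (6.3), fewer than $N$ of them have degree greater than one. So some $N$ consecutive maps have degree one. Two of the $N+1$ curves involved are isotopic. A closest such pair, together with the curves between them, gives a Levy cycle. ∎

## 7. Proof of Theorem B

We have proved $3\Rightarrow1$ and $1\Rightarrow2$. For $2\Rightarrow3$, Lemma 2.2 shows that it suffices to find an obstruction when the orbit $\tau_n=\sigma^no$ is unbounded. We may assume that $f$ has no Levy cycle.

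**Choice of rays.** Put $R_n=d_T(o,\tau_n)$, and write $\tau_n=\tau_{\varphi_n}(R_n)$ with $\varphi_n\in Q(X)$ of norm one. Note that $d_T(\tau_n,\tau_{n+1})\le R_1$. Choose $n_i\to\infty$ with
$$R_{n_i}=\max_{n\le n_i}R_n\longrightarrow\infty .$$
After passing to a diagonal subsequence, $\varphi_{n_i-j}\to q^j$ for every $j\ge0$. Put $G^j=V(q^j)$.

Fix $j,k,l\ge0$, and put $a=n_i-j$ and $b=n_i-l$. For $0\le t\le R_a$,
$$d_T(\sigma^k\tau_{\varphi_a}(t),\tau_b)\le R_a-t+d_T(\tau_{a+k},\tau_b).$$
Since $\operatorname{Ext}_{\tau_b}V(\varphi_b)=e^{-2R_b}$, (T3) gives
$$
e^{2t}\operatorname{Ext}_{\sigma^k\tau_{\varphi_a}(t)}V(\varphi_b)\le\exp\bigl(2(R_a-R_b)+2d_T(\tau_{a+k},\tau_b)\bigr).
$$
The right side is bounded independently of $i$ and $t$. When $j=k$ and $l=0$, it is at most $1$ by the choice of $n_i$. Letting $i\to\infty$, we obtain for all $t\ge0$
$$
e^{2t}\operatorname{Ext}_{\sigma^k\tau_{q^j}(t)}G^l\le\Lambda_{jkl}<\infty, \tag{7.1}
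$$
$$
e^{2t}\operatorname{Ext}_{\sigma^k\tau_{q^k}(t)}G^0\le1. \tag{7.2}
$$

**A lower bound at every depth.** For $k>N^2$, apply §§4–6 with $q=q^k$, $G=G^0$ and $\Lambda=1$. Hypothesis (4.1) is (7.2), and (6.1) follows from (7.1).

Since there is no Levy cycle, Proposition 6.1 shows that $u$ vanishes over the minimal components. Proposition 5.1 then gives
$$
\sum_C\sum_\delta\frac{\operatorname{mod}C}{\deg(f^k|\delta)}\ge w_{G^0}^2>0. \tag{7.3}
$$
Here $C$ runs over the maximal vertical cylinders of $q^k$, and $\delta$ over the essential lifts of the core of $C$ under $f^k$. The right side does not depend on $k$.

**The multicurve.** Let $\Gamma_0$ be the set of classes of cores of vertical cylinders of all the $q^j$. Let $\Gamma_k$ be the set of classes of their essential lifts under $f^k$.

Suppose that $\delta\in\Gamma_k$, with $k\ge0$, comes from a cylinder of $q^j$. The modulus of that cylinder grows like $e^{2t}$ along $\tau_{q^j}$. So (2.1) gives $\operatorname{Ext}_{\sigma^k\tau_{q^j}(t)}\delta\to0$. By (7.1) and (T3), $i(\delta,G^l)=0$ for every $l$. Hence $\delta$ has intersection number zero with every element of $\Gamma_0$.

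By Lemma 2.3, every element of $\Gamma_{l+k}$ is a lift under $f^l$ of an element of $\Gamma_k$. So it has intersection number zero with every element of $\Gamma_l$. Therefore $\Gamma=\bigcup_k\Gamma_k$ is a multicurve, and it contains the classes of all essential lifts of its elements.

By Lemma 2.3 again, $(M_\Gamma^k)_{\delta\gamma}$ is the sum of the reciprocal degrees of all lifts of $\gamma$ under $f^k$ in the class $\delta$. The cylinders of $q^k$ in the class $\gamma$ have total modulus at most $1/\operatorname{Ext}_o\gamma$. So (7.3) gives
$$
\sum_{\delta,\gamma\in\Gamma}\frac{(M_\Gamma^k)_{\delta\gamma}}{\operatorname{Ext}_o\gamma}\ge w_{G^0}^2\qquad\text{for all }k>N^2 .
$$
Thus $M_\Gamma^k$ does not tend to zero, and $\Gamma$ is a Thurston obstruction. ∎

**The criterion in Theorem A.** Apply Theorem B with $Y=\mathbb C\setminus f^{-1}(A)$, which is connected and has infinite degree over $X$. Normalize $\psi(\infty)=\infty$ by a Möbius map. The continuous map $\phi f\psi^{-1}:\mathbb C\to\widehat{\mathbb C}$ is holomorphic off a discrete set, so it is meromorphic. Uniqueness is proved in §9.

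## 8. Attracting cycles

We prove existence in Theorem C. Put $X=\widehat{\mathbb C}\setminus K$ and $Y=f^{-1}(X)$. By hypothesis, $Y\subset X$ and $f:Y\to X$ is a covering. Assume that it has no Thurston obstruction.

**Step 1: an auxiliary map of finite type.** Mark three points in each component of $U$. Let $X^+\supset X$ be the sphere with these points and $A$ removed. Let $\pi:\widetilde X\to X^+$ be the covering corresponding to the subgroup $\pi_1(X)$, and let $\iota:X\to\widetilde X$ be the lift of the inclusion.

The group $\pi_1(X)$ acts as a finitely generated Fuchsian group of the second kind. The cusps of $\widetilde X$ correspond to the points of $A$, and its ideal boundary circles correspond to the components of $U$. So $\pi$ has infinite degree, and there is a quasiconformal homeomorphism $\theta:X\to\widetilde X$ isotopic to $\iota$ through embeddings. Define
$$
f^+=\pi\circ\theta\circ f:Y\longrightarrow X^+ .
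$$
This is a quasiregular covering, with $Y\subset X^+$, of infinite degree on every component. By the measurable Riemann mapping theorem, it satisfies the hypotheses of Theorem B.

**Step 2: $f^+$ has no obstruction.** Every closed geodesic of $\widetilde X$ lies in its convex core. The map $\pi$ is injective on that core. Indeed, the core is a copy of the subsurface of $X^+$ with geodesic boundary that represents $X$. (If $X$ is an annulus, the core is one simple geodesic. If $X$ is a disc or a punctured disc, there are no closed geodesics.)

Consequently, a simple closed geodesic of $X^+$ that is homotopic into $X$ has exactly one closed lift under $\pi$, and this lift has degree one. Also, essential curves of $X$ that are isotopic in $X^+$ are isotopic in $X$.

Suppose that $\Gamma$ is an obstruction for $f^+$. By passing to a diagonal block, we may assume that its matrix is irreducible. Then each curve of $\Gamma$ is isotopic to a lift, and lifts lie in $Y\subset X$. So $\Gamma$ is represented by a multicurve of $X$. By the preceding paragraph, its matrices for $f$ and for $f^+$ coincide. This is a contradiction.

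**Step 3: an invariant structure outside $U$.** By Theorem B, the pullback map of $f^+$ has a fixed point $[\mu]$. So there is a quasiconformal homeomorphism $h$ of $X^+$, isotopic to the identity, with $h^*\mu=(f^+)^*\mu$ on $Y$.

Restrict the isotopy to $X$ and lift it, starting from $\iota$. This gives an embedding $\tilde h:X\to\widetilde X$ with $\pi\tilde h=h$. Put
$$\xi=\theta^{-1}\circ\tilde h:X\to X,\qquad\nu=(\pi\theta)^*\mu .$$
Then $\xi$ is a quasiconformal embedding that fixes the punctures and is isotopic to the identity through embeddings. Moreover,
$$
\xi^*\nu=h^*\mu=(f^+)^*\mu=f^*\nu\qquad\text{on }Y. \tag{8.1}
$$

**Step 4: surgery.** Enlarge the components of $U$ slightly to get $U'\Supset U$ with $f(\overline{U'})\subset U$. We keep the boundaries smooth, and the closures disjoint from each other and from $A$. Then $Y\cap\overline{U'}=\varnothing$.

The set $X\setminus\xi(X\setminus U')$ consists of annuli, each bounded by a component of $\partial U$ and a quasicircle. Interpolate quasiconformally on the annuli $U'\setminus\overline U$. This gives a quasiconformal homeomorphism $\eta$ of the sphere with
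$$\eta=\xi\ \text{ on }X\setminus U',\qquad\eta=\mathrm{id}\ \text{ on }K .$$
Since $\eta|X$ is homotopic to the identity, $\eta$ is isotopic relative to $K$ to a product of Dehn twists about the components of $\partial U$. We cancel these twists by changing the interpolation. Then $\eta$ is isotopic to the identity relative to $K$.

Put $f_1=f\circ\eta^{-1}$. This map is quasiregular, is holomorphic on $U$, and maps $U$ into $U$. By (8.1), it preserves $\nu$ on $f_1^{-1}(X)=\xi(Y)$.

We finish as in Shishikura's surgery principle [Shi]. Define a conformal structure $\nu'$ on $\bigcup_nf_1^{-n}(U)$ by pulling back the standard structure of $U$. Set $\nu'=\nu$ elsewhere. This structure is $f_1$-invariant almost everywhere. Along almost every orbit that enters $U$, each step before entry preserves $\nu$, except the last one. So $\nu'$ has bounded dilatation.

Let $\phi$ be a quasiconformal map integrating $\nu'$, and put $\psi=\phi\eta$, normalized so that $\psi(\infty)=\infty$. Then $\phi f\psi^{-1}=\phi f_1\phi^{-1}$ is meromorphic. The maps $\phi$ and $\psi$ are conformal on $U$ and isotopic relative to $K$. ∎

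## 9. Uniqueness, entire maps, and an example

**Uniqueness in Theorems A and C.** For Theorem A, take $U=\varnothing$ and $K=A$. Let $g_i=\phi_if\psi_i^{-1}$, for $i=1,2$, be two realizations. Put $K_1=\phi_1(K)$, $U_1=\phi_1(U)$ and $X_1=\widehat{\mathbb C}\setminus K_1$.

Let $\Phi$ have least dilatation among the quasiconformal maps isotopic to $\phi_2\phi_1^{-1}$ relative to $K_1$. Let $\mu$ be its Beltrami differential, which vanishes on $U_1$.

Lift this isotopy through $g_1$ and $g_2$, starting from $\psi_2\psi_1^{-1}$. The lifted isotopy extends to the sphere, and is constant on $g_1^{-1}(K_1)\cup\{\infty\}\supset K_1$. It ends at a map $\Psi$ in the class of $\Phi$ with $g_2\Psi=\Phi g_1$. The Beltrami differential of $\Psi$ is $g_1^*\mu$, so $\Psi$ is also extremal.

Suppose that $\mu\ne0$. By the Hamilton–Krushkal condition for extremality [GL], there are $r_n\in Q(X_1)$ of norm one with
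$$\int r_n\,g_1^*\mu\longrightarrow\|\mu\|_\infty .$$
A subsequence converges locally uniformly to some $r$ with $\|r\|\le1$. The $r_n$ have at most simple poles at the punctures, so the convergence is in $L^1$ outside every neighbourhood of $\overline{U_1}$. Since $g_1^*\mu$ vanishes near $\overline{U_1}$,
$$
\|\mu\|_\infty=\int r\,g_1^*\mu=\int(g_{1*}r)\,\mu\le\|g_{1*}r\|\,\|\mu\|_\infty .
$$
This contradicts Lemma 2.1. Hence $\Phi$ and $\Psi$ are Möbius maps. They agree on $K_1$, so they are equal, and they fix $\infty$. Thus $g_1$ and $g_2$ are affinely conjugate. ∎

**Proof of Corollary D.** The first part is the familiar reduction to Levy cycles for entire maps; compare [She, vS2]. Since $f$ has no poles, $\infty\in A$.

The map $f^k:\mathbb C\to\mathbb C$ is open. So the bounded disc inside any lift of $\gamma$ under $f^k$ maps properly onto the bounded disc inside $\gamma$. Distinct lifts of $\gamma$ are therefore never nested, and at most one of them lies in a given essential class.

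Let $\Gamma$ be a multicurve. Each nonzero entry of $M_\Gamma^k$ is then the reciprocal degree of a single chain of $k$ successive lifts, all in classes of $\Gamma$. If there is no Levy cycle, any $|\Gamma|$ consecutive steps of such a chain include one of degree at least $2$. Hence $M_\Gamma^k\to0$. So there is no obstruction, and Theorem C applies. The converse holds because a Levy cycle is an obstruction.

The second part follows the Levy–Berstein argument for polynomials. Assume the two listed conditions, and suppose that $(\gamma_i)$ is a Levy cycle. Let $D_i$ be the bounded disc inside $\gamma_i$. Let $D_i'$ be the bounded disc inside the degree one lift of $\gamma_{i+1}$ that is isotopic to $\gamma_i$. Then $f:D_i'\to D_{i+1}$ is a homeomorphism, and $D_i'\cap K=D_i\cap K$.

The orbit of a point of $K\cap D_0$ stays in these discs, and it eventually reaches one of the components $U_0$ in the statement. Then $U_0\subset D_i'$ for some $i$. The component of $f^{-1}(U)$ containing $U_0$ does not meet $\partial D_i'$, so it lies in $D_i'$. Hence $f$ is injective on it, which is a contradiction. ∎

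**An obstructed meromorphic map with no Levy cycle.** Let $R$ be a flexible Lattès map of degree $4$, let $A$ be its four postcritical points, and let $\gamma$ be an essential curve. Then $R^{-1}(\gamma)$ consists of two curves, each isotopic to $\gamma$ and of degree $2$.

In the annulus between them, take a disc $D$ containing two critical points $a,b$. Choose coordinates so that $\infty$ is an interior point of $D$. Let $E:\mathbb C\to\widehat{\mathbb C}\setminus\{a,b\}$ be a topological universal covering that equals the identity outside $D$.

The map $f=R\circ E$ satisfies the hypotheses of Theorem A. All the new lifts of $\gamma$ lie in $D$, so they are inessential. Hence $M_{\{\gamma\}}=(1)$, and $f$ is not realized.

Since $|A|=4$, a Levy cycle would be a single curve $\gamma'$. It could not be isotopic to $\gamma$, so $i(\gamma,\gamma')>0$. Put $\gamma'$ in minimal position with $\gamma$. Its degree one lift meets $f^{-1}(\gamma)$ in exactly $i(\gamma,\gamma')$ points. Being isotopic to $\gamma'$, it also meets $f^{-1}(\gamma)$ in at least $2\,i(\gamma,\gamma')$ points. So $f$ has no Levy cycle, and the criterion of [vS2] does not extend unchanged to meromorphic maps.
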